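\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\g{\mathfrak g}
\newcommand\Gbb{\mathbb G}
\newcommand\F{\mathcal F}
\newcommand\Rem{\mathcal R}
\newcommand\dd{\mathrm d}
\newcommand\Hol{\mathrm{Hol}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Log{\operatorname{Log}}
\newcommand\dv{\operatorname{div}}
\newcommand\TV{\mathrm{TV}}

\title{Universality of two-dimensional Yang--Mills theory\\ for non-integrable lattice actions}
\author{Claude}
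\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the two-dimensional Yang--Mills holonomy process is the continuum limit of every stable, smooth, finite-range gauge action with the symmetries of the square lattice. The structure group is any compact connected Lie group. The action may couple different plaquettes with strength of order one, as the Symanzik and Iwasaki actions do. The result holds for every infinite-volume Gibbs measure in the plane, and on closed square-tiled surfaces of any genus. It follows from an asymptotic integrability theorem: a gauge-equivariant change of variables, which barely moves macroscopic holonomies, turns the model into a single-plaquette model, up to an error in total variation smaller than any prescribed power of the lattice spacing.
\end{abstract}

\tableofcontents

\section{Introduction}

Lattice gauge theory rests on the expectation that its continuum limit does not depend on how the Yang--Mills action is discretized. Any local gauge-invariant action whose nondegenerate minima are the flat connections should lead to the same theory. Simulations use this freedom routinely, by adding rectangles and larger loops to Wilson's plaquette action \cite{Wil74,Sym83,LW85,Iwa83}.

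In dimension two the limit is known: it is the Yang--Mills holonomy process \cite{Dri89,Sen97,Lev03}. Several universality theorems are also known, including the recent one of Lemoine and Nohra \cite{LN26}. They concern measures of the form $\prod_pQ(U_p)\,dU$, with one factor for each plaquette. Such models are exactly solvable. In the plane, gauge fixing makes the plaquette variables independent, and on a surface there is an exact state-sum formula. Both properties are lost as soon as one term of the action involves two plaquettes.

This paper proves universality without exact solvability. The interaction between plaquettes is not assumed to be small, and reflection positivity is not used.

\subsection{Main result}

Let $G$ be a compact connected Lie group with Lie algebra $\g$ and a bi-invariant Riemannian distance $d_G$. A connection assigns $U_e\in G$ to each oriented edge $e=(e_-,e_+)$, with $U_{e^{-1}}=U_e^{-1}$. The holonomy of $\gamma=e_1\cdots e_n$ is $\Hol_\gamma(U)=U_{e_1}\cdots U_{e_n}$, and gauge transformations act by $U_e\mapsto j(e_-)U_ej(e_+)^{-1}$.

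We index the plaquettes of the square lattice by $\Z^2$ and put $B_R=\{-R,\dots,R\}^2$. We write $U_p$ for the counterclockwise holonomy around $p$, starting from its lower left corner. A connection is \emph{flat} on a set of plaquettes if $U_p=1$ there. The translate by $x\in\Z^2$ of a function $f$ is denoted by $f_x$.

An \emph{admissible density} is a smooth real function $\Phi$ of the edge variables of some square $B_r$ such that:
\begin{itemize}
\item[(H1)] $\Phi$ is gauge invariant and vanishes on flat connections;
\item[(H2)] $\Phi$ is invariant under the eight symmetries of the square;
\item[(H3)] the action $S=\sum_x\Phi_x$ is \emph{stable}: there is $c>0$ such that
\[
S(U)\geq c\sum_pd_G(U_p,1)^2
\]
whenever $U_p=1$ for all but finitely many $p$.
\end{itemize}
We study the Gibbs measures with weight $e^{-\beta S}$ as $\beta\to\infty$.

For $\xi\in\g$, let $U^\xi$ be the connection equal to $e^{i\xi}$ on the upward edges of abscissa $i\in\Z$, and to $1$ on horizontal edges. It has constant curvature. The formula
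\begin{equation}\label{eq:metric}
|\xi|^2=\frac{d^2}{du^2}\Big|_{u=0}\Phi(U^{u\xi})
\end{equation}
defines an invariant inner product on $\g$ (Lemma~\ref{lem:pointwise}). From now on the distance $d_G$, the Casimir eigenvalues $c_2(\lambda)$ and the heat kernel $p_t=\sum_{\lambda\in\widehat G}d_\lambda e^{-tc_2(\lambda)/2}\chi_\lambda$ refer to this inner product. We fix a smooth central function $s$ on $G$, invariant under inversion, equal to $\frac12d_G(\cdot,1)^2$ near $1$ and positive elsewhere.

The standard example is the plaquette--rectangle action for $G\subset\mathrm U(N)$,
\begin{equation}\label{eq:symanzik}
S=c_0\sum_pw(U_p)+c_1\sum_{P}w(\Hol_{\partial P}U),\qquad w(g)=\Re\Tr(1-g)=\tfrac12\|1-g\|^2,
\end{equation}
where $P$ runs over the rectangles made of two plaquettes. The triangle inequality bounds the second sum by eight times the first. Hence the action is admissible when $c_0>0$ and $c_0+8c_1>0$, and then $|\xi|^2=(c_0+8c_1)\Tr(\xi^*\xi)$. This covers the tree-level Symanzik action ($c_1=-1/12$) and the Iwasaki action ($c_1=-0.331$), both with $c_0=1-8c_1$. Already for $G=\mathrm U(1)$, the plaquette variables of \eqref{eq:symanzik} form an XY model in a magnetic field.

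We consider two kinds of surface $\Sigma$. Each carries a lattice $\Gbb_\beta$ whose plaquettes have area $1/\beta$.
\begin{itemize}
\item \emph{The plane.} Here $\Gbb_\beta=\beta^{-1/2}\Z^2$, and $\mu_\beta$ is any infinite-volume Gibbs measure.
\item \emph{A closed connected oriented square-tiled surface.} It is glued from finitely many squares of area $T$, with at least three corners at each vertex. Vertices of degree other than four are called cone points. Every genus and every total area occur. We cut each square into $L\times L$ plaquettes and set $\beta=L^2/T$. Now $\mu_\beta$ is the probability measure proportional to $e^{-\beta S}dU$.
\end{itemize}
The action needs a convention near the cone points. We take $\Phi$ in the pointwise positive form given by Lemma~\ref{lem:pointwise}, which leaves $S$ unchanged in the plane and on tori. For the boundedly many plaquettes $x$ whose $r$-neighbourhood is not a copy of $B_r$, we set $\Phi_x=s(U_x)$.

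Let $\Gamma$ be a finite connected graph embedded in $\Sigma$, with piecewise smooth edges. For a component $C$ of $\Sigma\setminus\Gamma$, let $|C|$ be its area, $g_C$ its genus, and $x_{C,j}(U)$ the holonomies of its oriented boundary cycles. The Yang--Mills holonomies of the edges of $\Gamma$ have the law \cite{Dri89,Sen97,Lev03}
\begin{equation}\label{eq:YM}
\mathrm{YM}_\Gamma(dU)=\frac1Z\prod_{C\text{ bounded}}\Bigg[\sum_{\lambda\in\widehat G}e^{-|C|c_2(\lambda)/2}\,d_\lambda^{2-2g_C}\prod_j\frac{\chi_\lambda(x_{C,j}(U))}{d_\lambda}\Bigg]dU .
\end{equation}
When $C$ is a disk, the bracket equals $p_{|C|}(\Hol_{\partial C}U)$.

A \emph{lattice approximation} of $\Gamma$ is a family of subgraphs $\varphi_\beta(\Gamma)\subset\Gbb_\beta$, where the $\varphi_\beta$ are orientation-preserving homeomorphisms of $\Sigma$. We require that $|\varphi_\beta(C)|\to|C|$ for each $C$, that $\varphi_\beta(\Gamma)$ avoid a fixed neighbourhood of the cone points, and that it have at most $\beta^{2/3}$ lattice edges. Approximations of bounded length, such as staircases, have only $O(\beta^{1/2})$ edges.

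\begin{theorem}[Universality for local actions]\label{thm:main}
Let $\Phi$ be an admissible density, and let $\Sigma$ and $\mu_\beta$ be as above. For every graph $\Gamma$ and every lattice approximation of it, the law of
\[
\big(\Hol_{\varphi_\beta(e)}(U)\big)_{e\in E(\Gamma)}
\]
under $\mu_\beta$ converges weakly to $\mathrm{YM}_\Gamma$ as $\beta\to\infty$.
\end{theorem}

The limit therefore depends on the action only through the inner product \eqref{eq:metric}. For instance, let $\gamma_\beta$ be a simple loop in the plane with $O(\sqrt\beta)$ edges, enclosing $(A+o(1))\beta$ plaquettes, where $A>0$. In every Gibbs measure, the expectation of $\chi_\lambda(\Hol_{\gamma_\beta})$ tends to $d_\lambda e^{-Ac_2(\lambda)/2}$.

\begin{remark}
Stability cannot be dropped. The adjoint Wilson action for $\mathrm{SU}(2)$ is nonnegative, satisfies (H1) and (H2), and gives a positive form \eqref{eq:metric}. It is invariant under $U_e\mapsto-U_e$ at each single edge, so the trace of the holonomy of a simple loop has expectation zero for all $\beta$. On the role of (H2), see Remark~\ref{rem:symmetry}.
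\end{remark}

\subsection{Asymptotic integrability and the mechanism of universality}

The reason for Theorem~\ref{thm:main} is that exact solvability is restored, to every order in $1/\beta$, by a change of variables.

\begin{theorem}[Asymptotic integrability]\label{thm:integrability}
Let $\Phi$ be admissible and let $k\geq2$ be an integer. There are smooth central functions $\omega_\beta$ on $G$, invariant under inversion, with
\begin{equation}\label{eq:omega}
\sup_{g\in G}\frac{|\omega_\beta(g)-\omega_\beta(1)|}{s(g)+\beta^{-1}}\xrightarrow[\beta\to\infty]{}0,
\end{equation}
such that the probability densities $Q_\beta=z_\beta^{-1}e^{-\beta(s+\omega_\beta)}$ have the following properties for all large $\beta$.
\begin{enumerate}
\item Let $\mu$ be the Gibbs measure on the torus $\Z^2/L\Z^2$, with $\beta^{1/3}\leq L\leq\beta^k$. There is a gauge-equivariant diffeomorphism $\Psi$ of the space of connections such that $\Psi_*\mu$ is within $\beta^{-k}$, in total variation, of the probability measure proportional to $\prod_pQ_\beta(U_p)\,dU$. Moreover, with $a_\beta(\lambda)=d_\lambda^{-1}\int_GQ_\beta\chi_\lambda$,
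\[
\int e^{-\beta S}dU=\big(1+O(\beta^{-k})\big)\,z_\beta^{L^2}\sum_{\lambda\in\widehat G}a_\beta(\lambda)^{L^2}.
\]
\item On $\Z^2$, let $N=\lceil\beta^k\rceil$. There is a gauge-equivariant diffeomorphism $\Psi$, involving finitely many edges, such that for every Gibbs measure $\mu$ the marginal of $\Psi_*\mu$ on the edges of $B_N$ is within $\beta^{-k}$, in total variation, of $\prod_{p\in B_N}Q_\beta(U_p)\,dU$.
\item In both cases, if $\gamma$ is a path made of $n\leq\beta$ distinct edges, then
\begin{equation}\label{eq:displacement}
\int d_G\big(\Hol_\gamma(\Psi U),\Hol_\gamma(U)\big)\,\mu(dU)\leq(\log\beta)^C\big(n^{1/2}\beta^{-1/2}+n\beta^{-3/4}\big),
\end{equation}
where $C$ does not depend on $\beta$, $L$, $\mu$ or $\gamma$.
\end{enumerate}
\end{theorem}

A macroscopic region has side of order $\sqrt\beta$. The theorem thus describes the joint law of all edge variables in much larger regions.

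The underlying idea is specific to dimension two, where the Yang--Mills equation says that the curvature is covariantly constant. Modulo the equation of motion, a local gauge-invariant function is therefore a function of one plaquette. Terms proportional to the equation of motion can be removed by a change of variables, at the price of terms of higher order and of a Jacobian. These are again local, and the procedure can be repeated.

\subsection{Relation with previous results}

The exact solution of single-plaquette models goes back to Migdal \cite{Mig75}; see also Witten \cite{Wit91}. Convergence of holonomies for such models was proved by Driver \cite{Dri89} in the plane and by Sengupta \cite{Sen92} on the sphere. Chevyrev--Shen \cite{CS26} proved universality at the level of distributional connections on the torus, and Dang--Nohra \cite{DN26} did so on compact surfaces; see also Chevyrev--Garban \cite{CG25}. Lemoine--Nohra \cite{LN26} obtained the Markovian holonomy fields constructed by L\'evy \cite{Lev10} as limits of single-plaquette models. In all these works the weight factorizes over plaquettes. To our knowledge, no continuum limit had been established for the non-abelian action \eqref{eq:symanzik} with $c_1\neq0$.

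The corresponding step for the Ising and dimer models, from the solvable model to small non-solvable perturbations of it, has been made by renormalization group methods; see \cite{GGM12} and the survey \cite{Giu21}. Our method is different and needs no small parameter other than $1/\beta$.

We use several known ideas. The removal of terms proportional to the equations of motion is standard in physics, and underlies the on-shell improvement of L\"uscher--Weisz \cite{LW85}. Transporting one measure to another along a flow is Moser's method \cite{Mos65}. L\"uscher \cite{Lus10} applied it to lattice gauge theory, with Haar measure as target and an expansion at strong coupling. Approximate transport was used to prove universality for random matrices in \cite{Shc14,BFG15,FG16}. Our energy estimate adapts Widman's hole-filling argument \cite{Wid71}. The last step of the proof uses the state-sum formula and follows the spectral argument of \cite{LN26}.

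Our results concern holonomies on square lattices. We do not address convergence in spaces of distributional connections, Markovian holonomy fields with jumps, or uniqueness of the Gibbs measure at fixed $\beta$.

\subsection{Probabilistic input and proof strategy}

We join $S$ to a single-plaquette action by a path $(S_t)_{t\in[0,1]}$. We then construct vector fields $V_t$ for which
\[
\partial_tS_t+V_tS_t-\beta^{-1}\dv V_t
\]
is of arbitrarily high order in the curvature and in $1/\beta$. If this expression vanished, the flow of $V_t$ would transport the Gibbs measures exactly. The construction is deterministic, and local on a scale that is a power of $\log\beta$.

Since the order is arbitrary, little has to be known about the non-integrable measures along the path. It suffices that the curvature is bounded by a negative power of $\beta$ with overwhelming probability. We prove this uniformly in the volume and in the Gibbs measure. Finally, the flow moves each edge by roughly $\beta^{-1/2}$, while a macroscopic loop has $\beta^{1/2}$ edges. The cancellation needed for \eqref{eq:displacement} comes from an integration by parts.

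Section~2 prepares the action and the interpolation. Section~3 constructs the vector fields. Section~4 proves the two theorems, assuming the energy estimate, which is proved in Section~5.

\section{Preliminaries on local actions}

\subsection{Lattices and Gibbs measures}

We treat together the plane, the tori of Theorem~\ref{thm:integrability} and the closed surfaces of Theorem~\ref{thm:main}. The integer $k\geq2$ is fixed, $\beta$ is large, and $h=1/\beta$. Constants $c,C>0$ and terms $o(1)$ may depend on $G$, $\Phi$, $k$ and the initial tiling, and are uniform in everything else. We write
\[
a\lesssim b\quad\text{if}\quad a\leq(\log\beta)^Cb\ \text{ for all large }\beta.
\]
Here $C$ may also depend on the number of derivatives taken and on the order of an expansion.

Two plaquettes are at distance one if they share a vertex, and $B(x,R)$ is the resulting ball. A \emph{chart} at $x$ is an isomorphism of $B_R$ onto $B(x,R)$. There are eight of them when $R$ is small compared with $L$ and with the distance from $x$ to the cone points. We put
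\[
s_p=s(U_p),\qquad E(A)=\sum_{p\in A}s_p ,
\]
and call $E(A)$ the \emph{energy} of the set of plaquettes $A$.

A \emph{Gibbs measure} for a locally finite sum of local functions is a probability measure with the following property. Given the variables outside a finite set of edges, those inside have density proportional to $e^{-\beta H}$ with respect to Haar measure, where $H$ is the sum of the terms involving these edges.

Fix an orientation of the edges and an orthonormal basis $(\xi_\alpha)$ of $\g$. For $i=(e,\alpha)$, let $\partial_i$ be the derivative along $U_e\mapsto e^{u\xi_\alpha}U_e$. These vector fields are orthonormal and divergence free for the product metric. For $V=\sum_iV_i\partial_i$ we thus have $\dv V=\sum_i\partial_iV_i$, and we write $V_e=\sum_\alpha V_{(e,\alpha)}\xi_\alpha\in\g$. Gauge transformations and lattice symmetries are isometries. If $V$ is gauge invariant, for example the gradient of a gauge-invariant function, then $V_e$ transforms by $\Ad j(e_-)$.

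\subsection{Lasso coordinates}\label{sec:lasso}

Let $o$ be the lower left corner of the plaquette $0\in B_R$. Consider the spanning tree of $B_R$ made of the horizontal line through $o$ and all vertical lines. Let $T_v$ be the holonomy from $o$ to $v$ along this tree, and set
\[
\widetilde U_e=T_{e_-}U_eT_{e_+}^{-1},\qquad g_p=T_vU_pT_v^{-1},
\]
where $v$ is the lower left corner of $p$. The connection $\widetilde U$ is gauge equivalent to $U$ and trivial on the tree. The lasso $g_p$ is the value of $\widetilde U$ on the bottom edge of $p$ times the inverse of its value on the top edge. Hence the $g_p$ can be prescribed freely, and each $\widetilde U_e$ is a product of at most $R+1$ of the $g_p^{\pm1}$. A gauge transformation conjugates all the $g_p$ by $j(o)$.

It follows that gauge-invariant functions on $B_R$ are the functions of $(g_p)$ that are invariant under simultaneous conjugation. Likewise, call a $\g$-valued function \emph{covariant} if it transforms by $\Ad j(o)$. Covariant functions are the equivariant functions of $(g_p)$.

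Let $\Log:G\to\g$ be the local inverse of $\exp$, multiplied by a smooth radial cutoff equal to one near $1$. Put $X_p=\Log g_p$. If $a$ is a $\g$-valued lattice one-form and $e^a$ is the connection $(e^{a_e})_e$, then
\begin{equation}\label{eq:linear}
X(e^a)=\dd a+O(|a|^2),
\end{equation}
where $(\dd a)_p$ is the circulation of $a$ around $p$. The map $\dd$ is onto $\g^{B_R}$.

We say that a gauge-invariant function $f$ on $B_R$ is \emph{of second order} if $f$ and its first derivatives vanish on flat connections. Then $|f|\leq C_fE(B_R)$, and
\[
f(e^a)=q_f(\dd a)+O(|a|^3)
\]
for a unique $\Ad$-invariant quadratic form $q_f$ on $\g^{B_R}$. This characterization shows that $f\mapsto q_f$ is compatible with translations and lattice symmetries. Every invariant quadratic form $q$ arises in this way, from $f=q(X)$.

\subsection{Equivalent densities}

Two densities are \emph{equivalent} if they differ by a finite sum of terms $f_y-f$, where $f$ is smooth, local, gauge invariant and zero on flat connections. Equivalent densities have the same Gibbs measures in the plane, the same action on large tori, and the same sum in (H3). They also give the same form \eqref{eq:metric}, since the translates of $U^\xi$ are gauge equivalent to it.

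In the next lemma, $s$ may be built from any invariant inner product, all choices being comparable.

\begin{lemma}[Pointwise stability]\label{lem:pointwise}
Every admissible density is equivalent to an admissible density such that, for some $r$,
\begin{equation}\label{eq:pointwise}
c\,s_0\leq\Phi\leq C\,E(B_r).
\end{equation}
In particular, \eqref{eq:metric} is an invariant inner product.
\end{lemma}

\begin{proof}
We have $\Phi(e^a)=\sum_pb_p((\dd a)_p)+O(|a|^2)$ for invariant linear forms $b_p$ on $\g$. A reflection changes the sign of a constant $\dd a$, so (H2) gives $\sum_pb_p=0$. Subtract $\sum_p[b_p(\Log U_p)-b_p(\Log U_0)]$ from $\Phi$ and average over the symmetries of the square. We obtain an equivalent admissible density of second order.

Let $b>2r$. Given $U$, let $U'$ agree with $U$ on $B_b$ and be flat outside $B_b$. It exists because the lassos can be prescribed freely. Apply (H3) to $U'$, and use $|\Phi_x|\leq CE(B(x,r))$ for $x\notin B_{b-r}$. This gives
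\[
\Xi:=\sum_{x\in B_{b-r}}\Phi_x+C'E(B_b\setminus B_{b-2r})-c'E(B_b)\geq0,
\]
with $c',C'>0$ independent of $b$. For large $b$, the number $\kappa=c'|B_b|-C'|B_b\setminus B_{b-2r}|$ is positive. The density $(\Xi+\kappa s_0)/|B_{b-r}|$ is symmetric and satisfies \eqref{eq:pointwise} with $b$ in place of $r$. It is equivalent to $\Phi$, because the coefficients of the added terms $s_p$ sum to zero.

Finally, \eqref{eq:metric} equals $2q_\Phi(\xi,\dots,\xi)$, which is positive definite by \eqref{eq:pointwise}.
\end{proof}

From now on we assume \eqref{eq:pointwise}, and we increase $r$ when convenient.

\begin{lemma}\label{lem:W}
There is a function
\begin{equation}\label{eq:W}
W=\Phi-s_0+\sum_j\big(f^j_{y_j}-f^j\big),
\end{equation}
with finitely many local gauge-invariant $f^j$ of second order, that is invariant under the symmetries of the square and satisfies
\begin{equation}\label{eq:qW}
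q_W\big((X_p+\xi)_p\big)=q_W(X)\qquad\text{for all $X$ and all }\xi\in\g .
\end{equation}
\end{lemma}

\begin{proof}
Write $q_\Phi(X)=\sum_{y,z}\langle X_y,q_{yz}X_z\rangle$, where $q_{zy}=q_{yz}^*$ and each $q_{yz}$ commutes with $\Ad$. Put $k_z=\sum_yq_{y,y+z}$, so that $k_{-z}=k_z^*$. Invariance under the rotation by $\pi$ gives $k_{-z}=k_z$. Thus $k_z$ is symmetric, and
\[
\langle X_0,k_zX_z\rangle=\tfrac12\langle X_0,k_zX_0\rangle+\tfrac12\langle X_z,k_zX_z\rangle-\tfrac12\langle X_z-X_0,k_z(X_z-X_0)\rangle .
\]
By \eqref{eq:metric}, $\sum_zk_z=\frac12\mathrm{Id}$. Therefore, modulo differences between invariant quadratic forms and their translates,
\[
q_\Phi(X)\equiv\sum_z\langle X_0,k_zX_z\rangle\equiv\tfrac12|X_0|^2-\tfrac12\sum_z\langle X_z-X_0,k_z(X_z-X_0)\rangle .
\]
Each such difference is the quadratic part of some $f_y-f$, and $q_{s_0}=\frac12|X_0|^2$. This gives \eqref{eq:W} and \eqref{eq:qW}. Averaging over the symmetries of the square preserves both.
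\end{proof}

\subsection{An interpolation of actions}\label{sec:interpolation}

Choose a function $\eta$ from the plaquettes to $[0,1]$, with Lipschitz constant at most $1/\log\beta$, as follows.
\begin{itemize}
\item In the plane, $\eta=1$ on $B_{3N}$ and $\eta=0$ outside $B_{4N}$, where $N=\lceil\beta^k\rceil$.
\item On a closed surface, $\eta=0$ within distance $\beta^{1/10}$ of the cone points and $\eta=1$ beyond distance $2\beta^{1/10}$. If there are no cone points, $\eta\equiv1$.
\end{itemize}
The support $\Lambda$ of $\eta$ has $O(\beta^{2k})$ plaquettes. For $t\in[0,1]$, set
\[
S^0_t=S-t\sum_{x\in\Lambda}\eta_xW_x .
\]

\begin{lemma}\label{lem:interpolation}
We have $S^0_t=\sum_x\Phi^0_{t,x}$, where $\Phi^0_{t,x}$ is a gauge-invariant function of second order on $B(x,r)$, with uniformly bounded derivatives, and
\begin{equation}\label{eq:interpolation}
c\,s_x-o(1)E(B(x,r))\leq\Phi^0_{t,x}\leq C\,E(B(x,r)).
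\end{equation}
If $\eta=1$ on $B(x,r)$, then $\Phi^0_{1,x}=s_x$.
\end{lemma}

\begin{proof}
Since $W$ is symmetric, $W_x$ is the average of the right side of \eqref{eq:W} over the eight charts at $x$. Moving the origin of a chart by $y_j$ is an invertible operation on charts. Summation by parts therefore gives
\[
\sum_x\eta_xW_x=\sum_x\eta_x(\Phi_x-s_x)+\sum_x\varepsilon_x .
\]
Here $\varepsilon_x$ is a combination of boundedly many copies of the $f^j$ centred at $x$, with coefficients $\frac18(\eta_y-\eta_x)$, $y\in B(x,r)$. In particular $|\varepsilon_x|\leq CE(B(x,r))/\log\beta$. Take $\Phi^0_{t,x}=(1-t\eta_x)\Phi_x+t\eta_xs_x-t\varepsilon_x$.
\end{proof}

\section{Proof of the normal form}

This section is deterministic. Every object is attached to a plaquette $x\in\Lambda$ and lives on a ball $B(x,\rho)$ with $\rho\lesssim1$. Such a ball has a chart, in which $x=0$ and we use the lasso coordinates. The radius $\rho$ may increase at each of the finitely many steps. We often omit the indices $t$ and $x$.

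\subsection{Local symbols}

\begin{definition}
A \emph{symbol} is a family of smooth functions $f_{t,x}$ on $B(x,\rho)$, with $\rho\lesssim1$, whose derivatives of each fixed order are $\lesssim1$ and continuous in $(t,U)$. It has \emph{order} $j$ if its derivatives of order less than $j$, including $f$ itself, vanish on flat connections. For $j\leq0$ this is no condition. We denote by $\F_m$ the space of finite sums
\[
\sum_{i\geq0}h^if_i,\qquad f_i\text{ a symbol of order }m-3i .
\]
A vector field or a field of linear maps belongs to $\F_m$ if its components do, uniformly, and it involves only edges of $B(x,\rho)$.
\end{definition}

These spaces decrease with $m$ and do not depend on the chart. They are stable under sums of $\lesssim1$ terms with uniform bounds, attached to plaquettes within distance $\lesssim1$ of $x$. By the Leibniz rule,
\begin{equation}\label{eq:rules}
\F_m\F_{m'}\subset\F_{m+m'},\qquad\partial_i\F_m\subset\F_{m-1},\qquad h\F_m\subset\F_{m+3}.
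\end{equation}
We give $h$ the weight three so that the Jacobian of a change of variables is always of higher order than its effect on the action. The functions $X_p$, and the components of $\nabla S^0$ near $x$, are symbols of order one.

\begin{lemma}\label{lem:taylor}
Write $E=E(B(x,\rho))$.
\begin{enumerate}
\item If $f\in\F_m$, $m\geq1$, then $|f|\lesssim E^{m/2}+h^{m/3}$. If $f\in\F_2$, then $|f|\lesssim E+h$.
\item Let $f$ be a gauge-invariant or covariant symbol of order $j\geq0$. There is an invariant, respectively equivariant, homogeneous polynomial $P$ of degree $j$ such that $f-P(X)$ has order $j+1$. Its coefficients are $\lesssim1$ and continuous in $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\widetilde U_e$ is a product of $\lesssim1$ lassos. So $U$ is at distance $\lesssim E^{1/2}$ from the flat connection $(T_{e_-}^{-1}T_{e_+})_e$. By Taylor's formula, a symbol of order $j\geq0$ is $\lesssim E^{j/2}$. This gives the first assertion.

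For the second, write $f=\widehat f((g_p)_p)$ as in Section~\ref{sec:lasso}. The function $\widehat f$ has derivatives $\lesssim1$ and vanishes to order $j$ at $(1,\dots,1)$. Let $P$ be the term of degree $j$ in the Taylor series of $\widehat f\circ\exp$ at $0$. Then $\widehat f-P\circ\Log$ vanishes to order $j+1$ at $(1,\dots,1)$, and a connection is flat exactly when all $g_p=1$.
\end{proof}

\subsection{Division by the equations of motion}

The next lemma is the lattice form of the statement that critical points have covariantly constant curvature.

\begin{lemma}\label{lem:eom}
Let $\rho\lesssim1$. There is a field $\mathcal L\in\F_0$ of linear maps from tangent vectors to $\g^{B_\rho}$, equivariant under gauge transformations, such that
\[
X_p-X_0\equiv(\mathcal L\nabla S^0)_p\pmod{\F_2},\qquad p\in B_\rho .
\]
\end{lemma}

\begin{proof}
Take a chart of radius $\lfloor\beta^{1/20}\rfloor$ at $x$, and extend $\eta$ from it to $\Z^2$ by the nearest-point projection. This preserves the Lipschitz bound and changes nothing within distance $\lesssim1$ of $x$. Define a symmetric operator $K$ on $\ell^2(\Z^2;\g)$, of range at most $2r$, by
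\[
\tfrac12\langle X,KX\rangle=\sum_yq_{\Phi^0_{t,y}}(X)=\tfrac12\|X\|^2+\sum_y(1-t\eta_y)\,q_{W_y}(X).
\]
The second equality follows from \eqref{eq:W} by telescoping. Taking quadratic parts in \eqref{eq:interpolation} and summing gives $c\leq K\leq M$ for a constant $M$. By \eqref{eq:qW}, the matrix $K$ fixes constant functions. Being symmetric, it preserves the sum of a finitely supported function.

The function $\mathcal E_e=\Ad(T_{e_-})(\nabla S^0)_e$ is a covariant symbol of order one, and $\mathcal E_e(e^a)=(\dd^*K\dd a)_e+O(|a|^2)$. Lemma~\ref{lem:taylor} and \eqref{eq:linear} give
\begin{equation}\label{eq:eom}
\mathcal E_e\equiv(\dd^*KX)_e\pmod{\F_2}.
\end{equation}

Fix $p\in B_\rho$ and $\xi\in\g$. Put $u=(\delta_p-\delta_0)\xi$, $J=\lceil(\log\beta)^2\rceil$, and
\[
\phi=M^{-1}\sum_{j<J}(1-K/M)^ju .
\]
Then $K\phi=u-(1-K/M)^Ju$, and $\|(1-K/M)^J\|\leq h$. The function $\phi$ is supported in $B_{\rho+2rJ}$, has norm at most $C|\xi|$, and has sum zero.

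For each plaquette $y$, choose a shortest dual path from $0$ to $y$. There is a real one-form $\alpha_y$, equal to $\pm1$ on the edges crossed by this path and to $0$ elsewhere, with $\dd\alpha_y=\delta_y-\delta_0$. As $\phi$ has sum zero, $\phi=\dd\theta$ for $\theta=\sum_y\alpha_y\phi_y$. We have $\theta_e=b_{p,e}\xi$, where the endomorphisms $b_{p,e}$ of $\g$ commute with $\Ad$, are continuous in $t$, and have norm $\lesssim1$. By \eqref{eq:eom}, modulo $\F_2$,
\[
\Big\langle\xi,\sum_eb_{p,e}^*\mathcal E_e\Big\rangle\equiv\langle\dd\theta,KX\rangle=\langle\xi,X_p-X_0\rangle-\big\langle(1-K/M)^Ju,X\big\rangle .
\]
The last term is $h$ times a symbol, so it lies in $\F_3$. Take $(\mathcal LV)_p=\sum_eb_{p,e}^*\Ad(T_{e_-})V_e$.
\end{proof}

Let $\mathcal P_m\subset\F_m$ be the space of finite sums of terms $h^iP(\Log U_x)$, where $P$ is an invariant homogeneous polynomial on $\g$ of degree at least $m-3i$, with coefficients $\lesssim1$ and continuous in $t$. Its elements are central functions of the single plaquette $x$.

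\begin{lemma}[Division]\label{lem:division}
\leavevmode
\begin{enumerate}
\item There is a gauge-invariant field $A_x\in\F_0$ of symmetric endomorphisms of the tangent space such that
\[
\eta_xW_x\equiv\langle\nabla S^0,A_x\nabla S^0\rangle\pmod{\F_3}.
\]
\item Let $m\geq3$ and let $f\in\F_m$ be gauge invariant. There are $\pi\in\mathcal P_m$ and a gauge-invariant vector field $Y\in\F_{m-1}$ such that
\[
f\equiv\pi+YS^0\pmod{\F_{m+1}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\overline X$ be the constant family equal to $X_0=\Log U_x$. By Lemma~\ref{lem:taylor}, \eqref{eq:qW} and Lemma~\ref{lem:eom},
\[
W_x\equiv q_W(X)=q_W(X-\overline X)\equiv q_W(\mathcal L\nabla S^0)\pmod{\F_3}.
\]
Regard $q_W$ as a symmetric matrix and take $A_x=\eta_x\mathcal L^*q_W\mathcal L$.

For the second assertion, write $f=\sum h^if_i$. Averaging over gauge transformations preserves orders and bounds, so we may take each $f_i$ gauge invariant. The terms with $3i>m$ lie in $\F_{m+1}$. For the others put $j=m-3i$, and let $P$ be the polynomial given by Lemma~\ref{lem:taylor} for $f_i$, so that $f_i\equiv P(X)$ modulo $\F_{j+1}$. If $j=0$, then $P$ is constant and $h^iP\in\mathcal P_m$. If $j\geq1$, then
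\[
P(X)=P(\overline X)+\langle X-\overline X,P'(X)\rangle,\qquad P'(X)=\int_0^1(\nabla P)\big(\overline X+u(X-\overline X)\big)\,du .
\]
The polynomial $P'$ is equivariant and homogeneous of degree $j-1$. By Lemma~\ref{lem:eom},
\[
f_i\equiv P(\overline X)+\langle\nabla S^0,\mathcal L^*P'(X)\rangle\pmod{\F_{j+1}},
\]
and $\mathcal L^*P'(X)$ is a gauge-invariant vector field in $\F_{j-1}$. Multiply by $h^i$ and sum over $i$.
\end{proof}

\subsection{Single-plaquette counterterms}

\begin{proposition}[Normal form]\label{prop:normal}
Let $m\geq3$. There are gauge-invariant vector fields $V_{t,x}\in\F_1$ and central functions $\omega_{t,x}\in\F_3$ of $U_x$, of class $C^1$ in $t$ and zero at $t=0$, such that the action
\[
S_t=S^0_t+\sum_{x\in\Lambda}\omega_{t,x}
\]
has the following properties.
\begin{enumerate}
\item[(a)] $\Rem_{t,x}:=-\eta_xW_x+\partial_t\omega_{t,x}+V_{t,x}S_t-h\dv V_{t,x}$ belongs to $\F_m$.
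\item[(b)] $V_{t,x}\equiv A_x\nabla S_t\pmod{\F_2}$.
\item[(c)] $|\omega_{t,x}(g)-\omega_{t,x}(1)|\leq o(1)\,(s(g)+h)$ for all $g\in G$.
\item[(d)] There are $\rho\lesssim1$ and a smooth central function $\omega_\beta$, invariant under inversion and independent of $x$ and $\eta$, such that $\omega_{1,x}=\omega_\beta(U_x)$ whenever $\eta=1$ on $B(x,\rho)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: induction on $m$.} We first obtain (a) with
\begin{equation}\label{eq:induction}
\omega_x,\ \partial_t\omega_x\in\mathcal P_3,\qquad V_x\equiv A_x\nabla S^0\pmod{\F_2}.
\end{equation}
These conditions imply (b), because the components of $\nabla(S_t-S_t^0)$ lie in $\F_2$. For $m=3$, take $\omega_x=0$ and $V_x=A_x\nabla S^0$. Since $h\dv V_x\in\F_3$, the first part of Lemma~\ref{lem:division} gives (a).

Suppose that $\Rem_x\in\F_m$. It is gauge invariant, so Lemma~\ref{lem:division} gives $\Rem_x\equiv\pi_x+Y_xS^0$ modulo $\F_{m+1}$. We add to $\omega_x$, $S_t$ and $V_x$ the corrections
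\[
\delta\omega_{t,x}=-\int_0^t\pi_{u,x}\,du,\qquad\delta S=\sum_y\delta\omega_y,\qquad\delta V_x=-Y_x-A_x\nabla\delta S .
\]
We have $\delta\omega_x\in\mathcal P_m$ and $\delta V_x\in\F_{m-1}\subset\F_2$, so \eqref{eq:induction} is preserved. The remainder changes by
\[
-\pi_x+V_x(\delta S)+(\delta V_x)(S_t+\delta S)-h\dv\delta V_x .
\]
By \eqref{eq:rules} and \eqref{eq:induction}, modulo $\F_{m+1}$,
\begin{align*}
V_x(\delta S)&\equiv\langle A_x\nabla S^0,\nabla\delta S\rangle,\\
(\delta V_x)(S_t+\delta S)&\equiv(\delta V_x)S^0=-Y_xS^0-\langle A_x\nabla\delta S,\nabla S^0\rangle,\\
h\dv\delta V_x&\equiv0 .
\end{align*}
The two scalar products cancel because $A_x$ is symmetric. Thus the change is congruent to $-\pi_x-Y_xS^0$, and the new remainder lies in $\F_{m+1}$.

\emph{Step 2: homogeneity.} The construction is local, so it can be run on $\Z^2$ with $\eta\equiv1$. In that case, at each use of Lemma~\ref{lem:division}, we apply it at $x=0$, average the output over the symmetries of the square, and translate the result to every $x$. The averaged output is still a solution. Indeed, the congruences are linear in $A$ and in $(\pi,Y)$, while $S^0$ and, by induction, the input are symmetric. We obtain translation-invariant and symmetric data. A reflection sends $U_0$ to a conjugate of $U_0^{-1}$, so the counterterms are invariant under inversion.

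For general $\eta$, each step at $x$ involves only $\eta$ and the earlier data within distance $\lesssim1$ of $x$. By induction, the congruence to be solved at $x$ is the homogeneous one as soon as $\eta=1$ on a sufficiently large ball of radius $\lesssim1$ around $x$. We choose the homogeneous solution there. This gives (d).

\emph{Step 3: cutoff.} Choose $a$ such that all coefficients of the polynomials in the $\omega_x$ are at most $(\log\beta)^{a-1}$. Let $\zeta(g)=\zeta_0((\log\beta)^{2a}s(g))$, where $\zeta_0$ is smooth, equal to one near $0$ and zero on $[1,\infty)$. Replace $\omega_x$ by $\zeta(U_x)\omega_x$. The difference and its $t$-derivative are symbols that vanish near the flat connections, so they lie in every $\F_j$. Hence (a), (b) and (d) persist.

On the support of $\zeta$ we have $|\Log g|\leq C(\log\beta)^{-a}$. The terms of $\omega_x$ without a factor $h$ have degree at least three, so they are now $o(1)s(g)$. The other terms have Lipschitz constant $\lesssim h$. Their variation between $1$ and $g$ is therefore $\lesssim h\sqrt{s(g)}\leq\sqrt h\,(s(g)+h)$. This proves (c).
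\end{proof}

\section{Transport maps and scaling limits}

\subsection{The approximate transport}

Put $\ell=\lceil\beta^{1/4}\rceil$. The following estimate is the only a priori information we need on the non-integrable measures. Its proof is independent of Sections~3 and~4 and is given in Section~\ref{sec:energy}.

\begin{proposition}[Energy estimate]\label{prop:energy}
Let $\Theta_x$ be continuous functions on the balls $B(x,r)$ such that
\begin{equation}\label{eq:Theta}
c\,s_x-o(1)E(B(x,r))-h\leq\Theta_x\leq C\,E(B(x,r))+h .
\end{equation}
There is $C'$ such that, for large $\beta$, every Gibbs measure $\nu$ of $\sum_x\Theta_x$ and every plaquette $x$ satisfy
\[
\nu\big(E(B(x,\ell))>C'\beta^{-1/2}\log\beta\big)\leq e^{-\beta^{1/3}}.
\]
\end{proposition}

Apply Proposition~\ref{prop:normal} with $m=12k+8$, and put
\[
V_t=\sum_{x\in\Lambda}V_{t,x},\qquad\Rem_t=\sum_{x\in\Lambda}\Rem_{t,x}=\partial_tS_t+V_tS_t-h\dv V_t .
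\]
The field $V_t$ involves finitely many edges. Its flow $(\Psi_t)_{t\in[0,1]}$ consists of gauge-equivariant diffeomorphisms, and we set $\Psi=\Psi_1$.

Let $\mu$ be a Gibbs measure for $S$. The difference $S_t-S$ is a finite sum, so
\[
\mu_t=Z_t^{-1}e^{-\beta(S_t-S)}\mu,\qquad Z_t=\mu\big(e^{-\beta(S_t-S)}\big),
\]
is a Gibbs measure for $S_t$. By Lemma~\ref{lem:interpolation} and Proposition~\ref{prop:normal}(c), the functions $\Theta_x=\Phi^0_{t,x}+\omega_{t,x}-\omega_{t,x}(1)$ satisfy \eqref{eq:Theta}, where $\omega_{t,x}=0$ for $x\notin\Lambda$. Thus Proposition~\ref{prop:energy} applies to $\mu_t$, uniformly in $t$.

\begin{proposition}\label{prop:transport}
Uniformly in $t\in[0,1]$ and in $\mu$,
\[
\|(\Psi_t)_*\mu-\mu_t\|_\TV+|\log Z_t|\lesssim\beta^{-k-1}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:taylor} and Proposition~\ref{prop:energy}, we have $|\Rem_{t,x}|\lesssim\beta^{-m/4}$ outside an event of $\mu_t$-probability at most $e^{-\beta^{1/3}}$. On that event, $|\Rem_{t,x}|\lesssim1$. Hence
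\begin{equation}\label{eq:remainder}
\beta\,\mu_t(|\Rem_t|)\lesssim\beta^{1+2k-m/4}=\beta^{-k-1}.
\end{equation}

Condition on the variables outside a finite set of edges containing all those involved in $V$ and in $S_t-S$. The logarithm of the Jacobian of $\Psi_t$ has derivative $(\dv V_t)\circ\Psi_t$. The derivative of $S_t\circ\Psi_t$ is $(\partial_tS_t+V_tS_t)\circ\Psi_t$. By the change of variables formula, $(\Psi_t^{-1})_*\mu_t$ has density
\[
w_t=Z_t^{-1}\exp\Big(-\beta\int_0^t\Rem_u\circ\Psi_u\,du\Big)
\]
with respect to $\mu$. Differentiating $\mu(w_t)=1$ gives $\partial_t\log Z_t=-\beta\mu_t(\Rem_t)$, and then
\[
\partial_tw_t=-\beta\big(\Rem_t\circ\Psi_t-\mu_t(\Rem_t)\big)w_t,\qquad\mu(|\partial_tw_t|)\leq2\beta\,\mu_t(|\Rem_t|).
\]
Integrate in $t$ and use \eqref{eq:remainder}.
\end{proof}

\subsection{Displacement of holonomies}

\begin{proposition}\label{prop:displacement}
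The estimate \eqref{eq:displacement} holds in the plane and on all the closed surfaces considered.
\end{proposition}

\begin{proof}
For an edge $e$ of $\gamma$, let $H_e$ be the holonomy of $\gamma$ from its origin to the vertex $e_-$, at the passage through $e$. For a tangent vector $V$, put
\[
\mathcal DV=\sum_{e\in\gamma}\pm\Ad(H_e)V_e\in\g,
\]
with the sign $+$ when $\gamma$ follows the orientation of $e$. The derivative of $\Hol_\gamma$ along $V$ is $(\mathcal DV)\Hol_\gamma$. Since $|\mathcal DV_t|\lesssim n$ everywhere, Proposition~\ref{prop:transport} shows that the left side of \eqref{eq:displacement} is at most
\begin{equation}\label{eq:length}
\int_0^1\mu\big(|\mathcal DV_t|\circ\Psi_t\big)\,dt\lesssim\int_0^1\mu_t(|\mathcal DV_t|)\,dt+n\beta^{-k-1}.
\end{equation}
By Proposition~\ref{prop:normal}(b), $V_t=A\nabla S_t+V'$, where $A=\sum_xA_x$ and $V'=\sum_xV'_x$ with $V'_x\in\F_2$.

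By Lemma~\ref{lem:taylor}, $|V'_e|\lesssim h+E(B_e)$, where $B_e$ is a ball of radius $\lesssim1$ around $e$. The edges of $\gamma$ are distinct, so each plaquette lies in $\lesssim1$ of these balls. Their union is covered by $O(1+n/\ell)$ balls of radius $\ell$. Proposition~\ref{prop:energy} gives
\begin{equation}\label{eq:quadratic}
\mu_t(|\mathcal DV'|)\lesssim nh+(1+n/\ell)\beta^{-1/2}\lesssim\beta^{-1/2}+n\beta^{-3/4}.
\end{equation}

For the other term, fix a unit vector $\xi\in\g$. Then $\langle\xi,\mathcal DA\nabla S_t\rangle=YS_t$, where $Y=A\mathcal D^*\xi=\sum_iy_i\partial_i$. The number of nonzero coefficients $y_i$ is $\lesssim n$. Each of them is $\lesssim1$, together with its derivatives of order one and two, because $H_e$ contains each edge variable at most once.

Put $F=\beta\,YS_t-\dv Y$. Integration by parts gives $\mu_t(fF)=\mu_t(Yf)$ for every smooth local function $f$. Therefore
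\[
\mu_t(F^2)=\beta\,\mu_t\Big(\sum_{i,j}y_iy_j\,\partial_i\partial_jS_t\Big)+\beta\,\mu_t\Big(\sum_j(Yy_j)\,\partial_jS_t\Big)-\mu_t(Y\dv Y).
\]
The first term is $\lesssim\beta n$, since $S_t$ has finite range and second derivatives $\lesssim1$. After another integration by parts, the second term equals $\mu_t(\sum_j\partial_j(Yy_j))$, which is $\lesssim n^2$. The third is also $\lesssim n^2$. As $|\dv Y|\lesssim n$ and $n\leq\beta$, we obtain
\[
\mu_t(|YS_t|)\lesssim h\big(\sqrt{\beta n}+n\big)\lesssim n^{1/2}\beta^{-1/2}.
\]
Sum over an orthonormal basis of $\g$, and combine with \eqref{eq:length} and \eqref{eq:quadratic}.
\end{proof}

\subsection{The effective plaquette weight}

Let $\omega_\beta$ be given by Proposition~\ref{prop:normal}(d). It satisfies \eqref{eq:omega} by part (c). Define $Q_\beta$ and $a_\beta(\lambda)$ as in Theorem~\ref{thm:integrability}. The coefficients $a_\beta(\lambda)$ are real, because $Q_\beta$ is invariant under inversion.

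We use the state-sum formula in the following form \cite[Theorem~1.3]{LN26}. Consider a connected oriented surface of genus $g$ made of $n$ plaquettes. Fix the variables on its boundary edges, and let $x_1,\dots,x_b$ be the boundary holonomies. Then the integral of $\prod_pQ_\beta(U_p)$ over the interior edges equals
\begin{equation}\label{eq:statesum}
\sum_{\lambda\in\widehat G}a_\beta(\lambda)^n\,d_\lambda^{2-2g}\prod_{j=1}^b\frac{\chi_\lambda(x_j)}{d_\lambda}.
\end{equation}
By gauge invariance, fixing the boundary variables is the same here as fixing the conjugacy classes of the $x_j$. The series converges absolutely since $Q_\beta$ is smooth.

\begin{lemma}\label{lem:spectral}
If $n/\beta\to A\in(0,\infty)$, then
\begin{equation}\label{eq:clt}
\sum_\lambda d_\lambda^2\,\big|a_\beta(\lambda)^n-e^{-Ac_2(\lambda)/2}\big|\longrightarrow0 .
\end{equation}
If $n\geq\beta^2$, the sum of $d_\lambda^2|a_\beta(\lambda)|^n$ over nontrivial $\lambda$ is $O(e^{-c\beta})$.
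\end{lemma}

\begin{proof}
Let $D=\dim G$. By \eqref{eq:omega}, $Q_\beta$ is proportional to $\exp(-\beta s+o(1)(1+\beta s))$. Hence
\begin{equation}\label{eq:gaussian}
c\beta^{D/2}e^{-C\beta s}\leq Q_\beta\leq C\beta^{D/2}e^{-c\beta s},
\end{equation}
and under $Q_\beta$ the variable $\sqrt\beta\Log g$ converges, with all its moments, to a standard Gaussian vector of $\g$. We have $a_\beta(\lambda)=d_\lambda^{-1}\int Q_\beta\,\Re\chi_\lambda$ and
\[
\Re\chi_\lambda(e^\xi)=d_\lambda+\tfrac12\Tr\big(\lambda(\xi)^2\big)+O_\lambda(|\xi|^3).
\]
It follows that $\beta(1-a_\beta(\lambda))\to c_2(\lambda)/2$. So each term of \eqref{eq:clt} tends to zero.

The heat kernel satisfies the Gaussian bound $p_u\leq Cu^{-D/2}e^{-cs/u}$ for $u\leq1$. With \eqref{eq:gaussian}, this gives constants $\alpha,\alpha'\in(0,1)$ such that $Q_\beta\geq\alpha p_{\alpha'h}$. Therefore
\[
|a_\beta(\lambda)|\leq1-\alpha+\alpha e^{-\alpha'hc_2(\lambda)/2}\leq\exp\big(-c\min\{hc_2(\lambda),1\}\big).
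\]
By Plancherel's formula, $\sum_\lambda d_\lambda^2a_\beta(\lambda)^2=\|Q_\beta\|_2^2\leq C\beta^{D/2}$. The representations with $c_2(\lambda)>\beta$ thus contribute at most $C\beta^{D/2}e^{-c(n-2)}$ to $\sum d_\lambda^2|a_\beta(\lambda)|^n$. For the others, $|a_\beta(\lambda)|^n\leq e^{-cnhc_2(\lambda)}$. Both assertions follow, since $\sum d_\lambda^2e^{-uc_2(\lambda)}<\infty$ for all $u>0$, and $c_2$ is bounded below by a positive constant on nontrivial representations.
\end{proof}

\subsection{Proof of the main theorems}

By Lemma~\ref{lem:interpolation} and Proposition~\ref{prop:normal}(d), there is $\rho\lesssim1$ such that the term of $S_1$ attached to $x$ is
\begin{equation}\label{eq:final}
\Phi^0_{1,x}+\omega_{1,x}=(s+\omega_\beta)(U_x)\qquad\text{whenever $\eta=1$ on }B(x,\rho).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:integrability}]
On the torus, \eqref{eq:final} holds for every $x$. So $\mu_1$ is the single-plaquette measure with weight $Q_\beta$, and $Z_1$ is the ratio of the integrals of $e^{-\beta S_1}$ and $e^{-\beta S}$. The first assertion follows from Proposition~\ref{prop:transport} and from \eqref{eq:statesum} with $g=1$ and $b=0$.

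In the plane, condition $\mu_1$ on all edges except the interior edges of $B_{2N}$. By \eqref{eq:final}, the conditional density is proportional to $\prod_{p\in B_{2N}}Q_\beta(U_p)$. Integrate the interior edges of the annulus $B_{2N}\setminus B_N$, which has more than $\beta^2$ plaquettes. By \eqref{eq:statesum} and Lemma~\ref{lem:spectral}, this gives a factor $1+O(e^{-c\beta})$, uniformly in the boundary variables. The measure $\prod_{p\in B_N}Q_\beta(U_p)\,dU$ has mass one, so it is within $O(e^{-c\beta})$ of the marginal of $\mu_1$ on $B_N$. Proposition~\ref{prop:transport} now gives the second assertion. The third is Proposition~\ref{prop:displacement}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k=2$ and $\mu=\mu_\beta$. Each path $\varphi_\beta(e)$ consists of at most $\beta^{2/3}$ distinct edges. By Proposition~\ref{prop:displacement}, $\Psi$ moves its holonomy by $\lesssim\beta^{-1/12}$ in expectation. By Proposition~\ref{prop:transport}, it is therefore enough to prove the convergence under $\mu_1$. We use below that, under product Haar measure, the holonomies of the paths $\varphi_\beta(e)$ are independent and Haar distributed.

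\emph{The plane.} Translates of Gibbs measures are Gibbs measures, so we may assume that $\varphi_\beta(\Gamma)$ lies in $B_{\lceil\beta\rceil}$. By the previous proof, we may replace $\mu_1$ by $\prod_{p\in B_N}Q_\beta(U_p)\,dU$. Integrate all edges outside $\varphi_\beta(\Gamma)$ by means of \eqref{eq:statesum}. The region between the graph and $\partial B_N$ contributes $1+o(1)$. A bounded component $\varphi_\beta(C)$ has $(|C|+o(1))\beta$ plaquettes. By \eqref{eq:clt}, its contribution converges uniformly to the corresponding bracket of \eqref{eq:YM}. This proves the theorem in the plane.

\emph{Closed surfaces.} Around each cone point, let $D_i$ be the disk formed by the plaquettes within distance $3\beta^{1/10}$ of it. These disks are disjoint from each other and from $\varphi_\beta(\Gamma)$. The holonomy $y_i$ of $\partial D_i$ is a product of conjugates of the plaquette holonomies of $D_i$. By the Cauchy--Schwarz inequality and Proposition~\ref{prop:energy}, with $\mu_1$-probability tending to one,
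\begin{equation}\label{eq:cone}
d_G(y_i,1)\leq C\beta^{1/10}E(D_i)^{1/2}\lesssim\beta^{1/10-1/4}\qquad\text{for all }i .
\end{equation}

Condition on all edges of the closed disks $D_i$. The terms of $S_1$ to which \eqref{eq:final} does not apply depend only on these edges. So the conditional density is proportional to the product of $Q_\beta(U_p)$ over the plaquettes outside the disks. By \eqref{eq:statesum}, the conditional density of the holonomies of the paths $\varphi_\beta(e)$ is proportional to
\[
\prod_C\Bigg[\sum_\lambda a_\beta(\lambda)^{n_C}d_\lambda^{2-2g_C}\prod_j\frac{\chi_\lambda(x_{C,j})}{d_\lambda}\prod_{D_i\subset\varphi_\beta(C)}\frac{\chi_\lambda(y_i^{-1})}{d_\lambda}\Bigg],
\]
where $n_C/\beta\to|C|$. On the event \eqref{eq:cone}, the last product has modulus at most one and tends to one for each $\lambda$. By \eqref{eq:clt} and dominated convergence, the whole expression converges uniformly to the unnormalized density in \eqref{eq:YM}. That density has positive integral, so the normalized conditional laws converge to $\mathrm{YM}_\Gamma$, uniformly on the event \eqref{eq:cone}. The theorem follows.
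\end{proof}

\begin{remark}\label{rem:symmetry}
In the plane and on the tori $\Z^2/L\Z^2$, where one can use translations as the only charts, (H2) served three purposes. It removed the linear part of $\Phi$, it made the endomorphisms $k_z$ symmetric, and it removed the linear term of $\chi_\lambda$ in Lemma~\ref{lem:spectral}. If $G$ is semisimple, all three are automatic: $\g$ has no nonzero invariant linear form, and an endomorphism commuting with $\Ad$ is scalar on each simple ideal. In these geometries both theorems then hold without (H2), except that $\omega_\beta$ need not be invariant under inversion.
\end{remark}

\section{Proof of the energy estimate}\label{sec:energy}

We compare a connection on a disk with a nearly flat connection having the same boundary values. Such a competitor always exists: since $G$ is compact and connected, the boundary holonomy can be spread evenly over the disk at a very small cost. The comparison bounds the energy inside the disk by the energy of a thin shell around it, and we iterate this over the radius.

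\begin{lemma}[Filling a disk]\label{lem:filling}
Let $D$ be a union of $n\leq\beta$ plaquettes that is homeomorphic to a closed disk. For any values of the boundary edges, the set of values of the interior edges for which $E(D)\leq C/n$ has Haar measure at least $\beta^{-Cn}$.
\end{lemma}

\begin{proof}
Gauge transformations preserve the energy and Haar measure. We may thus assume that all boundary edges carry $1$, except one positively oriented edge $e_0$. Write $U_{e_0}=e^\xi$ with $|\xi|\leq\operatorname{diam}G$.

There is a real one-form $\alpha$ on $D$, equal to $1$ on $e_0$ and to $0$ on the other boundary edges, with $\dd\alpha=1/n$ on every plaquette. Indeed, start from the indicator of $e_0$. The remaining discrepancy has sum zero, and it can be corrected along dual paths in $D$, which cross only interior edges.

The connection $U_e=e^{\alpha_e\xi}$ has the prescribed boundary values, and all its plaquette holonomies equal $e^{\xi/n}$. If every interior edge is moved by at most $h\leq1/n$, each plaquette holonomy stays within $C/n$ of $1$, so that $E(D)\leq C/n$. There are at most $2n$ interior edges, and a ball of radius $h$ in $G$ has measure at least $\beta^{-C}$.
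\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
For a vertex $v$, let $D(v,R)$ be the union of the balls $B(y,R)$ over the plaquettes $y$ containing $v$. If $x$ is at distance more than $10\ell$ from the cone points, let $v$ be a corner of $x$ and put $\ell'=\ell$. Otherwise, let $v$ be the nearby cone point and put $\ell'=12\ell$. In both cases $B(x,\ell)\subset D(v,\ell')$. For $\ell'\leq R\leq3\ell'$, the set $D(v,R)$ is a closed disk, made of one square of side $R+1$ for each corner at $v$. Write $E_R=E(D(v,R))$ and $\tau=\beta^{-1/2}\log\beta$. The choice of $\ell$ gives
\begin{equation}\label{eq:scales}
\ell^{-2}+h\ell^2\log\beta\leq C\tau .
\end{equation}

Fix an integer $R\in[\ell',2\ell']$, and condition on all edges except the interior edges of $D(v,R)$. The conditional density is proportional to $e^{-\beta H}$, with $H=\sum_{y\in D(v,R+r)}\Theta_y$. The shell energy $\Delta=E_{R+2r}-E_R$ is fixed by the conditioning. Summing \eqref{eq:Theta} and using \eqref{eq:scales}, we get for large $\beta$
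\[
\tfrac c2E_R-\Delta-C\tau\leq H\leq C(E_R+\Delta+\tau).
\]
By the upper bound, Lemma~\ref{lem:filling} and \eqref{eq:scales}, the conditional partition function is at least $\exp(-C\beta(\Delta+\tau))$. By the lower bound, the conditional probability that $E_R>M(\Delta+\tau)$ is then at most
\[
\exp\big(-\beta(\tfrac c2M-C)(\Delta+\tau)\big)\leq e^{-\beta\tau},
\]
provided that the constant $M$ is large enough.

There are $O(\ell)$ values of $R$. Hence, outside an event of probability $O(\ell e^{-\beta\tau})\leq e^{-\beta^{1/3}}$, all of them satisfy $E_R\leq M(E_{R+2r}-E_R+\tau)$. Equivalently,
\[
E_R\leq\vartheta\,(E_{R+2r}+\tau),\qquad\vartheta=\frac M{M+1}<1 .
\]
Iterate this $\lfloor\ell'/2r\rfloor$ times, starting from $R=\ell'$. Since $s$ is bounded, $E_{2\ell'}\leq C\ell^2$, and we obtain
\[
E(B(x,\ell))\leq E_{\ell'}\leq C\ell^2\vartheta^{\lfloor\ell'/2r\rfloor}+M\tau\leq(M+1)\tau
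\]
for large $\beta$.
\end{proof}

\end{document}
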